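\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness of Kerr--AdS black holes]{Uniqueness of slowly rotating Kerr--anti-de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a stationary axisymmetric vacuum black hole with negative cosmological constant, connected nondegenerate horizon and standard conformal infinity is Kerr--anti-de Sitter, provided its angular velocity lies below a threshold that depends only on an upper bound for its temperature. Nothing is assumed about its mass, area or curvature, or about its distance from a known solution.
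\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A vacuum black hole in equilibrium is expected to have no features other than its mass and spin. When the cosmological constant $\Lambda$ vanishes, this was proved by Israel \cite{Isr} in the static case, and by Carter and Robinson \cite{Car71,Rob} in the axisymmetric case. Recent preprints treat several horizons \cite{HKWX} and dispense with axisymmetry \cite{Rad,HLLZ,Ale}.

For $\Lambda<0$, normalized so that $\Ric=-3g$, the known black holes with spherical infinity are Carter's \emph{Kerr--anti-de Sitter} (Kerr--AdS) metrics \cite{Car68}:
\begin{multline}\label{kerr}
(r^2+a^2c^2)\Big(\frac{dr^2}{P}+\frac{dc^2}{Q}\Big)\\
+\frac{Q\,(a\,dT-(r^2+a^2)d\Phi)^2-P\,(dT-a(1-c^2)d\Phi)^2}{r^2+a^2c^2},
\end{multline}
where $P=(r^2+a^2)(r^2+1)-2mr$, $Q=(1-c^2)(1-a^2c^2)$ and $|a|<1$. It is an old question whether there are others. Alexakis \cite{Ale} reduces the rotating case, under global hypotheses, to the axisymmetric one, which he leaves open. The Carter--Robinson argument does not apply there, because the area density of the Killing orbits is no longer harmonic and the equations do not reduce to a harmonic map.

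Earlier global results concern static spacetimes: anti-de Sitter space itself \cite{BGH,Qing,Wang}, and black holes of nonpositive mass with hyperbolic infinity \cite{CS,LN}. With rotation, Mars and Senovilla \cite{MS} characterize the Kerr--NUT--AdS family locally by an algebraic condition on the Weyl tensor, and Chru\'sciel, Delay and Klinger \cite{CDK} construct stationary solutions near static ones by the implicit function theorem. We know of no result that excludes rotating black holes far from the known family. Here we exclude them at small angular velocity.

\begin{thm}\label{main}
For every $L>0$ there is an $\varepsilon>0$ such that each regular axisymmetric AdS black hole with surface gravity $\kappa\le L$ and angular velocity $|\Omega|\le\varepsilon$ is isometric to a Kerr--AdS exterior.
\end{thm}

Thus, at each temperature, the known slowly rotating black holes are the only ones. The constant $\varepsilon$ is not effective, and the problem for large $|\Omega|$ remains open.

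\subsection{The class of black holes}
Let $\Sigma$ be a closed rectangle. Two opposite sides are the \emph{horizon} $\Gamma_H$ and \emph{infinity} $\Gamma_\infty$, and the other two are the \emph{axes}. Reflecting $\Sigma\setminus\Gamma_\infty$ across the horizon and the axes gives an open annulus $S$ made of four copies. A \emph{regular axisymmetric AdS black hole} is a solution of $\Ric=-3g$ of the form
\[
g=h-N^2dt^2+f^2(d\phi-\omega\,dt)^2,\qquad t\in\R,\quad \phi\in\R/2\pi\mathbb Z,
\]
where $h$ is a metric and $N>0$, $f>0$, $\omega$ are functions on the interior of $\Sigma$, subject to two conditions.
\begin{itemize}
\item \emph{Horizon and axes.} The data extend smoothly to $S$. The function $N$ is odd across the horizon, $f$ is odd across the axes, and all other parities are even. On the axes $|df|=1$. On the horizon $|dN|=\kappa>0$ and $\omega=\Omega$ are constant.
\item \emph{Infinity.} The function $1/N$ defines a smooth conformal boundary over $\Gamma_\infty$, on which $N^{-2}g$ induces $-dt^2+d\theta^2+\sin^2\theta\,d\phi^2$.
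\end{itemize}
This is the Carter--Robinson setting, with the boundary condition of anti-de Sitter space.

\subsection{Outline of the proof}
The proof combines a gap theorem with a compactness theorem.

The gap theorem says that a solution whose Weyl tensor is pointwise close to a static tensor of Petrov type D, and whose twist is small, is Kerr--AdS. It follows from the maximum principle for one complex scalar. It is a Lorentzian relative of the theorem of Wu and LeBrun on Einstein four-manifolds with $\det W^+>0$ \cite{Wu,LeB}.

For compactness we use the complex Euclidean section, as in \cite{CDK}. Its imaginary part turns out to be pointwise $O(|\Omega|)$, which allows blow-up arguments of the kind used by Anderson and Chang--Ge \cite{And00,And08,CG}. The main difficulty is to prevent curvature from escaping to infinity. We show that such a loss would make all three eigenvalues of the trace-free boundary Weyl tensor nonnegative.

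The limit as $\Omega\to0$ is static, and three maximum principles show that it has type D. One of them concerns the weighted curvature $F$ below. This function is used for compact toric Einstein manifolds by Chu--Stern \cite{ChS} and Broder--Lafuente \cite{BL}; see also Li--Sun \cite{LS}. The lifting device of Remark \ref{lift} is also taken from \cite{ChS,BL}.

\subsection{Organization}
The reduced equations are collected in \S\ref{s2}, and the gap theorem is proved in \S\ref{s3}. Sections \ref{s4} and \ref{s5} contain the estimates in the interior and near infinity. We identify the limit and prove Theorem \ref{main} in \S\ref{s6}.

\section{The reduced Einstein equations}\label{s2}

\subsection{Notation}
Norms and operators refer to $h$, whose Gauss curvature is $K$. Put $\rho=Nf$ and
\[
p=\frac{df}f,\quad u=\frac{dN}N,\quad s=p+u,\quad b=\frac{p-u}2,\quad \tau=\frac{f\,d\omega}{2N},\quad b_\pm=b\mp\tau .
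\]
Then $\curl\tau=2b\wedge\tau$, and the Einstein equations are
\begin{gather}
\dv p+s\cdot p=3-2|\tau|^2,\quad \dv u+s\cdot u=3+2|\tau|^2,\quad \dv\tau=-2p\cdot\tau,\label{E1}\\
\nabla s=(K+3)h-p\otimes p-u\otimes u+2\tau\otimes\tau .\label{E2}
\end{gather}
We call a solution \emph{static} if $\tau=0$.

In an oriented orthonormal frame $e_1,e_2$, we identify a real one-form $a$ with $a_1+ia_2$, and the trace-free part of a symmetric tensor $T$ with $T_{11}-T_{22}+2iT_{12}$. The null vectors $n_\pm=N^{-1}(\partial_t+\omega\partial_\phi)\pm f^{-1}\partial_\phi$ satisfy, for vector fields $V$ on $\Sigma$,
\[
\nabla_Vn_\pm=\pm\mathsf a(V)n_\pm,\qquad \nabla_{n_\pm}V=\tfrac12s(V)n_\pm-b_\pm(V)n_\mp ,
\]
with $\mathsf a=\tau$. The same formulas define $\mathsf a$ and $b_\pm$ in a boosted frame $e^{\pm\alpha}n_\pm$. Write $\nabla e_1=\varpi\otimes e_2$.

As in \cite{GHP}, a quantity has weight $(j,l)$ if this boost and a rotation of the frame by $\beta$ multiply it by $e^{j\alpha-il\beta}$. Its covariant derivative is $\nabla=d-j\mathsf a+il\varpi$, and we set $\partial=\nabla_1-i\nabla_2$, $\db=\nabla_1+i\nabla_2$. Thus $b_\pm$ has weight $(\pm2,1)$, and
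\begin{equation}\label{E3}
\partial s=6-|s|^2,\qquad \db s=-\tfrac12s^2-2b_+b_-,\qquad \partial b_\pm=-s\cdot b_\pm .
\end{equation}
The first equation says that $\Delta\rho=6\rho$.

\subsection{Curvature formulas}
Up to constant factors, the nonzero components of the Weyl tensor $W$ are
\[
\lambda=\tfrac14|s|^2-1-q,\qquad \Psi_\pm=-\db b_\pm-sb_\pm,\qquad\text{where } q=b_+\bar b_- .
\]
We put $|W|=|\lambda|+|\Psi_+|+|\Psi_-|$. Note that
\[
\re\lambda=p\cdot u+|\tau|^2-1=-K-1,\qquad \im\lambda=2b\wedge\tau ,
\]
so that $[\partial,\db]=2lK-2ij\im\lambda$ in weight $(j,l)$. Differentiating the definitions and using \eqref{E3} gives the Bianchi identities
\begin{equation}\label{B}
\begin{aligned}
\db\lambda+\tfrac32s\lambda&=\bar b_-\Psi_+, &\qquad \partial\Psi_++\tfrac12\bar s\Psi_+&=3\lambda b_+,\\
\partial\lambda+\tfrac32\bar s\lambda&=b_+\bar\Psi_-, & \db\bar\Psi_-+\tfrac12s\bar\Psi_-&=3\lambda\bar b_- .
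\end{aligned}
\end{equation}
Hence $F=\rho^{3/2}\lambda$ satisfies
\begin{equation}\label{F}
\Delta F=3qF-\rho^{3/2}\Psi_+\bar\Psi_- .
\end{equation}

Let $E$ be the symmetric tensor with trace $-\re\lambda$ and trace-free part $\Psi=\frac12(\Psi_++\Psi_-)$. The definitions give
\begin{gather}
\frac{\Hess N}N=h+E+3\tau\otimes\tau,\qquad \frac{\Hess f}f=(1-\re\lambda)h-E-\tau\otimes\tau,\label{H}\\
\nabla\tau=-p\otimes\tau-\tau\otimes p+O(|W|).\label{dt}
\end{gather}
We will use three functions, the first of which is classical \cite{BGH,CS,Qing}:
\[
w=|dN|^2-N^2,\quad Y=\frac{N^2}{f^2}\big(|df|^2-f^2-1\big),\quad J=|df|^2-f^2+2f^2\re\lambda .
\]
By \eqref{B} and \eqref{H},
\begin{equation}\label{dw}
\begin{aligned}
dw&=2N^2(E+3\tau\otimes\tau)(u),\\
\db J&=f^2\big(-3u\re\lambda-\bar u\Psi+\bar\tau(\Psi_+-\Psi_-)-2(p\cdot\tau)\tau\big).
\end{aligned}
\end{equation}

\begin{lem}
For a static solution, with $D=3\lambda u+\bar u\Psi$,
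\begin{align}
\Delta\lambda+3s\cdot d\lambda&=-12\lambda-3\lambda^2-|\Psi|^2,\label{Sl}\\
\Delta w+(p-u)\cdot dw&=\Delta Y+3(p-u)\cdot dY=N^2(3\lambda^2+|\Psi|^2),\label{Sw}\\
\Delta J+3(u-p)\cdot dJ&=|u|^{-2}(D-6\lambda u)\cdot dJ\qquad\text{where }u\ne0.\label{SJ}
\end{align}
\end{lem}
\begin{proof}
Equation \eqref{Sl} is \eqref{F} expanded. By \eqref{H} we have $\partial u=2-\lambda-|u|^2$ and $\partial\bar u=\bar\Psi-\bar u^2$. Applying $\partial$ to $\db w=N^2(\bar u\Psi-\lambda u)$ and using \eqref{B} gives the equation for $w$. The static equations are symmetric in $N$ and $f$, so there is a corresponding equation for $|df|^2-f^2$. Its operator $\Delta+(u-p)\cdot\nabla$ annihilates $f^2/N^2$, and the equation for $Y$ follows.

Finally, $\db J=-f^2D$. Compute $\partial D$ in the same way and substitute $\Psi=(D-3\lambda u)/\bar u$. The terms without $D$ add up to $6\lambda(1+\lambda-p\cdot u)=0$, leaving
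\[
\partial D=3b\bar D-(\bar u+\tfrac12\bar s)D+|u|^{-2}(D-6\lambda u)\cdot D .
\]
This gives \eqref{SJ}.
\end{proof}

\begin{remark}\label{lift}
Let $k$ be a positive integer. On even functions near an axis, $\Delta+kp\cdot\nabla$ is the Laplacian of the smooth metric $h+c^2f^2g_{S^k}$, where $1/c$ is the value of $|df|$ on the axis. So the strong maximum principle holds across the axis for this operator, also after adding a bounded drift. The same applies to $ku\cdot\nabla$ at the horizon, and to both terms at a corner.
\end{remark}

\subsection{Boundary values at infinity}\label{bdry}
Near $\Gamma_\infty$ take $e_1=u/|u|$. By the Fefferman--Graham expansion \cite{FG}, $g$ agrees with anti-de Sitter space up to a relative error $O(N^{-3})$. In particular $w\to-1$, $Y\to0$ and $\tau=O(N^{-3})$. Moreover $N^3W$ extends smoothly to the boundary. Since the boundary is conformally flat, the components with exactly one normal index vanish there \cite{AM}. Thus the boundary values $\hat\lambda,\hat\Psi_\pm$ of $N^3\lambda,N^3\Psi_\pm$ are real. Define $\hat E$ likewise. As $Nb_\pm\to\frac i2\cot\theta$, the left column of \eqref{B} gives
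\begin{equation}\label{cons}
\frac d{d\theta}(\hat\lambda\sin\theta)=\hat E_{22}\cos\theta,\qquad\text{while}\qquad \hat E_{11}+\hat E_{22}+\hat\lambda=0 .
\end{equation}

\section{A gap theorem for the Weyl tensor}\label{s3}

Where $\lambda\neq0$, put
\[
R_+=-\frac{\Psi_+}{3\lambda},\qquad R_-=-\frac{\bar\Psi_-}{3\lambda},\qquad X=R_+R_- .
\]
The function $X$ does not depend on the frame, and $X=1$ implies type D.

\begin{prop}\label{gap}
There is a $\delta>0$ with the following property. Suppose that a regular axisymmetric AdS black hole has $\lambda$ and $\hat\lambda$ nowhere zero, and that
\begin{equation}\label{pinch}
|\arg\lambda|+\big||R_+|-1\big|+|R_--\bar R_+|+\frac{|\tau|^2}{|\lambda|}\le\delta
\end{equation}
everywhere. Then it is a Kerr--AdS exterior.
\end{prop}

\subsection{The Weyl tensor has type D}
By \eqref{B} and \eqref{F},
\begin{gather}
\partial\log F=-3b_+R_-,\quad \db\log F=-3\bar b_-R_+,\quad \Delta\log F=3q-9X(\lambda+q),\label{lF}\\
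\partial\log R_+=\bar s-\big(1-\tfrac1{3X}\big)\partial\log F,\quad \db\log R_-=s-\big(1-\tfrac1{3X}\big)\db\log F.\label{lR}
\end{gather}
Let $\zeta=\log X$. On $R_+$ the commutator $[\partial,\db]$ equals $-4(1+\lambda)$, so
\[
\Delta\zeta=2\Delta\log\rho-2\dv\Big(\big(1-\tfrac1{3X}\big)d\log F\Big)-4(1+\lambda).
\]
Since $\Delta\log\rho=2-4(\lambda+q)$, we obtain, with the complex bilinear dot product,
\begin{equation}\label{zeta}
\Delta\zeta+\frac2{3X}\,d\log F\cdot d\zeta=2(X-1)\big(9\lambda+(9-X^{-1})q\big).
\end{equation}

Write this as $\Delta\zeta+B\cdot d\zeta=V\zeta$. For small $\delta$, \eqref{pinch} and \eqref{lF} give
\[
\re V\ge|\lambda|+|b|^2,\qquad |\im B|\le C(\delta|b|+|\tau|).
\]
Decreasing $\delta$ if necessary, we get
\[
\tfrac12(\Delta+\re B\cdot\nabla)|\zeta|^2\ge|d\zeta|^2-|\im B||\zeta||d\zeta|+\re V|\zeta|^2\ge0 .
\]

We turn to the boundary. The singular terms in \eqref{B} must cancel. Hence $R_+=\bar R_-=-p/\bar p$ on the axes and $R_+=\bar R_-=u/\bar u$ on the horizon, and $\zeta=0$ on these three sides. Near the open side $\Gamma_\infty$, \eqref{lR} gives
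\[
e_1\zeta=2s_1-4\varpi_2-4i\tau_2+(3-X^{-1})(b_+R_-+\bar b_-R_+)+i\,e_2\log(R_+/R_-).
\]
Here $s_1=2+O(N^{-2})$ and $\varpi_2=1+O(N^{-2})$. By \S\ref{bdry}, $\zeta$ is therefore real on $\Gamma_\infty$, while its conformal normal derivative $Ne_1\zeta$ is imaginary. So $|\zeta|^2$ has zero normal derivative there. The drift is locally bounded in the metric $N^{-2}h$. The maximum principle and Hopf's lemma now give $X\equiv1$.

\subsection{Integration of the equations}
The rest is a version of the classical integration of type D metrics. The Killing field below is that of \cite{HS}; compare \cite{MS}.

Let $z=\lambda^{-1/3}=r+iy$, and rotate and boost the frame so that $R_\pm=1$. Then \eqref{lF} and \eqref{lR} become
\begin{equation}\label{D1}
\begin{gathered}
b_+=\partial\log z-\tfrac12\bar s,\qquad \bar b_-=\db\log z-\tfrac12s,\\
\partial\log R_+=2\partial\log z,\qquad \db\log R_+=-2\db\log z,
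\end{gathered}
\end{equation}
together with
\begin{equation}\label{D2}
\Delta\log z=1+z^{-3},\qquad\text{or equivalently}\qquad \Delta z=s\cdot dz .
\end{equation}

A field $\eta_+n_++\eta_-n_-$ is a constant combination of $\partial_t$ and $\partial_\phi$ exactly when
\begin{equation}\label{Kill}
\nabla\eta_\pm=\tfrac12s\,\eta_\pm-b_\mp\eta_\mp .
\end{equation}
We claim that $\eta_-=R_+^{1/2}\partial z$, $\eta_+=R_-^{1/2}\db z$ is a complex solution. By \eqref{D1} and \eqref{D2},
\[
\db\eta_-=\Delta z-z^{-1}\partial z\,\db z=\tfrac12s\eta_--b_+\eta_+ .
\]
Writing $\eta_-=z(R_+^{-1/2}b_++\frac12R_+^{1/2}\bar s)$ and using \eqref{E3},
\[
\partial\eta_-=z(\partial b_++\tfrac12\partial\bar s)+\bar s\,\partial z=\tfrac12\bar s\eta_--\bar b_+\eta_+ .
\]
The equations for $\eta_+$ follow by symmetry. On $\Gamma_\infty$ the functions $R_\pm$ were real before the change of frame, and equal to $1$ at the corners. So $e_1$ is still normal there, and $\eta_\pm/N$ has real limits. The constant combination is therefore real. This means that $dr=r_1e^1$ and $dy=y_2e^2$.

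The second line of \eqref{D1} now determines the connection:
\[
\mathsf a=-|z|^{-2}(ry_2e^1+yr_1e^2),\qquad \varpi=|z|^{-2}(rr_1e^2-yy_2e^1).
\]
It follows that $e^k=|z|\,d\xi_k$ for two functions $\xi_1,\xi_2$. The vector $e_1$ is tangent to the axes and normal to the other two sides, so $(\xi_1,\xi_2)$ maps $\Sigma$ diffeomorphically onto a rectangle. We have $r=r(\xi_1)$ and $y=y(\xi_2)$, and \eqref{D2} gives
\[
r''=r'\partial_{\xi_1}\log\rho,\qquad y''=y'\partial_{\xi_2}\log\rho .
\]
Since $r$ is unbounded, $\rho$ is a constant multiple of $r'c'$ for a monotone function $c(\xi_2)$, which we normalize to have range $[-1,1]$. Moreover $y=ac+n$ with constants $a,n$.

For any solution of \eqref{Kill}, write $\eta_++\eta_-=r'\alpha/|z|$ and $\eta_+-\eta_-=c'\beta/|z|$. Then \eqref{Kill} becomes
\[
d\alpha=2\mu y\,dc,\qquad d\beta=2\mu r\,dr,\qquad\text{where }\mu=(\beta+a\alpha)/|z|^2,
\]
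and these equations make $\mu$ constant. For $\partial_\phi$ we have $\alpha=0$ at $c=\pm1$, and hence $\mu\ne0$. So $\int_{-1}^1y\,dc=0$, that is, $n=0$. The solutions $(\alpha,\beta)$ are then spanned by $(1,-a)$ and $(-a(1-c^2),r^2+a^2)$. Thus $g$ has the form \eqref{kerr}, with $P(r)=r'^2$ and $Q(c)=c'^2$ still to be found.

The equation $\Delta\rho=6\rho$ reads $P_{rr}+Q_{cc}=12(r^2+a^2c^2)$. As $Q(\pm1)=0$, there are constants $k,P_1,P_0$ with
\[
Q=(1-c^2)(k-a^2c^2),\qquad P=r^4+(k+a^2)r^2+P_1r+P_0 .
\]
Multiplying the first equation of \eqref{D2} by $|z|^2z^2$ and taking real parts gives $P_1=-2$ and $P_0=a^2k$. Also $k>a^2$, because $Q$ is positive on $(-1,1)$ and has simple zeros at $\pm1$. Rescaling $r$ and $a$ by $\sqrt k$ yields \eqref{kerr} with $m=k^{-3/2}$. The horizon is the largest root of $P$, and regularity of the axis fixes the period of $\Phi$. This proves Proposition \ref{gap}. \qed

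\section{A priori estimates in the interior}\label{s4}

From now on $g_j$ is a sequence of regular axisymmetric AdS black holes with $\kappa_j\le L$ and $\Omega_j\to0$. We pass to subsequences freely and often omit the index. Constants $C$ do not depend on $j$.

\subsection{Static local limits}

\begin{lem}\label{v}
If $|\Omega|<1$, then $v=f(\omega-\Omega)/N$ satisfies $|v|\le|\Omega|$.
\end{lem}
\begin{proof}
The functions $\omega_\pm=\omega\pm N/f$ have $d\omega_\pm=\mp2(N/f)b_\pm$. By \eqref{E3} they solve elliptic equations without zeroth order terms. They equal $\Omega$ on the horizon and $\pm1/\sin\theta$ at infinity, and they tend to $\pm\infty$ at the axes. Hence $\omega_-<\Omega<\omega_+$ in the interior, that is, $|v|<1$. Since $2\tau=dv-2vb$, \eqref{E1} gives
\[
\Delta v+s\cdot dv=4(|b|^2-|\tau|^2)v=4(1-v^2)|b|^2v+v(4vb-dv)\cdot dv .
\]
As $v=-\Omega\sin\theta$ on $\Gamma_\infty$ and $v=0$ on the other sides, the maximum principle applies.
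\end{proof}

Substituting $t=-it_E$ and $\chi=\phi-\Omega t$ turns $g$ into a complex Einstein metric $\gamma+ik$, where
\[
\gamma=h+(1-v^2)N^2dt_E^2+f^2d\chi^2,\qquad k=2vNf\,d\chi\,dt_E .
\]
With $\kappa t_E$ and $\chi$ as angles, both tensors are smooth on $\R^2\times S^2$, and $S$ is a totally geodesic surface there. Lemma \ref{v} gives $\sup|k|_\gamma\to0$. By symmetry, $k$ is trace-free and divergence-free. Put $\mathcal R=|\Rm_\gamma|+|\nabla k|^2$.

\begin{lem}\label{loc}
Suppose that $r_j\le1$ and $\mathcal R\le Cr_j^{-2}$ on $B_{r_j}(o_j)\subset S$. Divide lengths by $r_j$, pull back by the exponential map to a small fixed disc, and normalize the one-jets of $N$ and $f$ at $o_j$ by constant factors. Then a subsequence of $(h,N,f,\tau,W)$ converges smoothly to a static solution with $\Lambda=-3\lim r_j^2$, and $r_j^2\mathcal R$ converges to the norm of its curvature.
\end{lem}
\begin{proof}
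Pull back by the exponential map of $\gamma$ and use harmonic coordinates. Then $\gamma$ is bounded in $W^{2,p}$ and $k$ in $C^1$. By the gauge conditions on $\gamma$ and $k$, the Einstein equation for $G=\gamma+ik$ takes the form
\[
\gamma^{ab}\partial_a\partial_bG+O(|k|)*\partial^2G=\partial G*\partial G+6r_j^2G .
\]
This system is elliptic for large $j$, so all derivatives of $G$ are bounded. By interpolation, $k\to0$ smoothly. Along $S$, the quantities $v$ and $\tau$ are smooth functions of the components of $k,\nabla k$, and vanish with them. Likewise $W$ is a smooth function of the components of $\Rm_\gamma,k,\nabla k,\nabla^2k$. Finally $N$ and $f$ converge by \eqref{H}, integrated along radial geodesics.
\end{proof}

We call such a limit a \emph{local limit}. If $\Lambda=0$, it satisfies $\lambda=p\cdot u=-K$, together with \eqref{Sl} without the term $-12\lambda$.

\subsection{Blow-up analysis}

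\begin{lem}\label{blow}
Suppose that $r_j\to0$ and $\mathcal R\le Cr_j^{-2}$ on $B_{R_jr_j}(o_j)$, where $R_j\to\infty$. Then the local limit extends to a complete solution on $\R^2$. Either it is flat, or some component of $\{\rho\ne0\}$ is the orbit space of a Schwarzschild exterior.
\end{lem}
\begin{proof}
We work in the rescaled metric. Suppose that $\re\lambda\le-c<0$ at bounded distance from $o_j$. In at most $R_j/2$ unit steps, each decreasing $\re\lambda$, we reach a point where $\re\lambda$ is within $C/R_j$ of its infimum on the unit ball. The local limit there has a negative minimum of $\lambda$, contradicting \eqref{Sl} and Remark \ref{lift}. So $K\le o(1)$ on bounded sets, and the pull-backs converge on the whole plane, with $\lambda\ge0$. By \eqref{Sl} the limit is flat or $\lambda>0$.

Assume that $\lambda>0$, and let $\mathcal D$ be a component of $\{\rho\neq0\}$, with signs chosen so that $N,f>0$ on it. It is a convex polygon. We have $|s|^2=4|b|^2+4\lambda>0$ and
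\[
\nabla s=-\lambda h-\tfrac12s\otimes s-2b\otimes b .
\]
Hence $\sqrt\rho$ is concave and $1/|s|$ is Lipschitz, so the metric $|s|^2h$ is complete on $\mathcal D$. Let $\rho^*$ be a conjugate of the harmonic function $\rho$. Then $(\rho^*,\rho)$ is a local isometry from $(\mathcal D,|s|^2h)$ to the hyperbolic half-plane, and hence a diffeomorphism. It extends to $\partial\mathcal D$ as a local homeomorphism. The extension is onto the closed half-plane, because descending gradient lines of the concave function $\sqrt\rho$ have finite length. So it is a homeomorphism.

An axis meets the horizon only once. Therefore $\{N=0\}$ corresponds to an interval $I$ of the line $\rho=0$, possibly empty or unbounded. Regard $\log N$ as an axisymmetric harmonic function on $\R^3$ minus the axis. Its gradient is at most $1/\rho$, since $|u|\le|s|$. Subtract the Weyl potential of the rod $I$, which behaves like $\log\rho$ along $I$ and obeys the same gradient bound. The difference is harmonic away from the endpoints of $I$, with gradient at most $2/\rho$. Averaging this bound over small and large spheres shows that the difference is entire and constant. The rod solution is flat unless $I$ is a bounded segment, in which case it is Schwarzschild.
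\end{proof}

Let $A$ be the area of the horizon, $d$ the distance to $\Gamma_H$, and $\ell=\min\{1,\sqrt A+d\}$.

\begin{prop}\label{curv}
We have $\mathcal R\le C\ell^{-2}$.
\end{prop}
\begin{proof}
Otherwise choose $o_j$ at which $\ell^2\mathcal R$ is at least half its supremum, and apply Lemma \ref{blow} with $r_j=\mathcal R(o_j)^{-1/2}$. The limit is not flat, so it contains a compact horizon edge. Then $d(o_j)$ and the length of $\Gamma_H$ are $O(r_j)$, and $f=O(r_j)$ on $\Gamma_H$. So $\ell(o_j)\le Cr_j$, a contradiction.
\end{proof}

By Lemma \ref{loc}, $|W|\le C\ell^{-2}$, and $\ell|\tau|\to0$ uniformly. In particular $|\Hess f|\le Cf\ell^{-2}$. If $\ell|p|$ is large at a point, then the descending gradient line of $f$ reaches an axis within distance $2/|p|$. Integrating along it, and arguing likewise for $N$, we find
\begin{equation}\label{grad}
|df|^2\le1+\frac{Cf^2}{\ell^2},\qquad |dN|^2\le\kappa^2+\frac{CN^2}{\ell^2},\qquad |u|\le\frac C{\min\{1,d\}} .
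\end{equation}

\begin{prop}\label{neck}
On $\{d\le1\}$ we have $N\le C\ell$. If $A_j\to0$, then $N\to0$ uniformly on this set.
\end{prop}
\begin{proof}
If $A_j$ is bounded below, use \eqref{grad}. Suppose that $A_j\to0$, and apply Lemma \ref{blow} at a pole of the horizon with $r_j=\sqrt{A_j}$. A flat limit would have a horizon of infinite area. So $\Sigma$ converges at this scale to Schwarzschild. (The exponential map is injective on bounded parts of $\mathcal D$, by unique lifting of paths from a corner.)

Fix a small $\delta'>0$. Call $r$ \emph{good} if $\{r/2\le d\le2r\}$, after rescaling lengths and $N$, is $\delta'$-close in $C^3$ to a flat half-annulus on which $N=1$ and $f$ is the distance to the axis. For a fixed large $R$, let $r_j\le1$ be maximal such that all $r\in[R\sqrt{A_j},r_j)$ are good. Then $r_j/\sqrt{A_j}\to\infty$.

Suppose that $r_j\to0$. At scale $r_j$ we obtain a static limit with $\Lambda=0$ and $N>0$, which is complete except at one puncture. All radii below $1$ are good. Hence $(\rho^*,\rho)$ are coordinates on a punctured half-disc, and in them $\log N$ is an axisymmetric harmonic function with gradient $O(|\rho^*+i\rho|^{-1})$. It therefore extends smoothly across the puncture. So does $h$, which is recovered from $\log N$ by Weyl's quadrature. The completed solution has bounded curvature and no horizon. By the proof of Lemma \ref{blow} it is flat, and then $N$ is constant. This contradicts the maximality of $r_j$.

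So $r_j$ is bounded below. Since $\kappa\le L$, we have $N\le C\sqrt A$ for $d\le R\sqrt A$. Across each good annulus $N$ changes by a factor of at most $\sqrt2$. Together with \eqref{grad}, this gives $N\le CA^{1/4}\ell^{1/2}$ on $\{d\le1\}$, which proves both claims.
\end{proof}

Consequently
\begin{equation}\label{crude}
w,\ Y,\ N^2|W|\ \le\ C(1+N^2),
\end{equation}
and $d\to\infty$ along any sequence of points with $N\to\infty$.

\section{A priori estimates near infinity}\label{s5}

Define $\sigma=\sigma_j\ge1$ and $x$ by
\[
\sigma^3=\max\{1,\sup N^3|W|\},\qquad x=\sigma/N,
\]
so that $|W|\le x^3$. We first describe the region where $x$ is small, and then bound $\sigma$.

\subsection{Uniform asymptotics}

\begin{lem}\label{asym}
There is a universal $x_0>0$ such that, on $\{x\le x_0\}$,
\[
|\tau|\le Cx^3,\qquad |u|=1+O(x^2),\qquad f/N=(1+O(x^2))\sin\theta ,
\]
and, up to errors $O(\sigma^3x^{1/2})$,
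\begin{equation}\label{exp}
N^3\lambda=\hat\lambda,\quad N^3\Psi_\pm=\hat\Psi_\pm,\quad N(w+1)=-2\hat E_{11},\quad NY=-2\hat E_{22}.
\end{equation}
Here functions on $\Gamma_\infty$ are extended along the gradient lines of $N$. The metric $\hat g=x^2(h+f^2d\phi^2)$ is uniformly $C^{1,\alpha}$ up to the boundary, and the components of $x^{-3}W$ define a uniformly $C^{1/2}$ tensor.
\end{lem}
\begin{proof}
A prime denotes differentiation with respect to $\log N$ along gradient lines. Since $2b\wedge\tau=\im\lambda$, we have
\begin{equation}\label{swap}
(\tau\cdot u)p=(\tau\cdot u)u+2(b\cdot u)\tau+O(|u||W|).
\end{equation}
As long as $x$, $|\tau|$ and $\big||u|-1\big|$ are small, $p\cdot u$ is close to $1$. Then \eqref{dt} and \eqref{swap} give $|\tau|'\ge-\frac52|\tau|-Cx^3$. Integrating from infinity gives $|\tau|\le Cx^3$. By \eqref{dw},
\begin{equation}\label{wp}
w'=2N^2(E_{11}+O(x^6)),
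\end{equation}
so $|w+1|\le C\sigma^2x$ and $|u|^2=1+O(x^2)$. By continuity, these estimates hold on $\{x\le2x_0\}$ for a universal $x_0$. There $(\log(f/N))'=p\cdot u/|u|^2-1=O(x^2)$.

By \eqref{H} and the conformal change formulas, $\hat g$ has bounded curvature on this collar, and $\Hess_{\hat g}x=O(x)$. Its boundary is a totally geodesic round sphere of radius $\sigma\ge1$. So the double of the collar has harmonic charts of uniform size.

By the conformal covariance of the Bianchi identity, $x^{-1}W^a{}_{bcd}$ is divergence-free for $x^2g$. Its electric and magnetic parts form a complex trace-free symmetric tensor $\mathcal W$ on a slice $\{t=\mathrm{const}\}$. The orthonormal components of $\mathcal W$ are those of $x^{-3}W$, so they are bounded. The lapse of $x^2g$ is constant, and $\mathcal W$ is invariant under $\partial_t$ and $\partial_\phi$. The identity therefore gives
\[
|d^{\hat\nabla}\mathcal W|\le Cx^{-1}|\tau||\mathcal W|\le C .
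\]
By \S\ref{bdry}, the rescaled Weyl tensor extends continuously to the double by reflection. The operator $d^{\hat\nabla}$ has injective symbol on trace-free symmetric tensors. Interior $W^{1,6}$ estimates on the double thus bound $\mathcal W$ in $C^{1/2}$. Our frame is parallel along gradient lines up to $O(x)$, so the first two parts of \eqref{exp} follow. Integrating \eqref{wp} gives the third.

Finally, let $Z=N^2(J-1)/f^2=Y+2N^2\re\lambda$. By \eqref{dw} and \eqref{swap},
\[
Z'=O(x^2)Z-N^2\big(3\re\lambda+\re\Psi+O(x^6)\big).
\]
Integrating from infinity, where $Z=0$, gives the last part, because $2E_{22}=-\re(\lambda+\Psi)$.
\end{proof}

\subsection{Curvature does not escape to infinity}

\begin{prop}\label{sigma}
The sequence $\sigma_j$ is bounded.
\end{prop}
\begin{proof}
Suppose that $\sigma\to\infty$. Points with $N\asymp\sigma$ have $d\to\infty$, so we can take local limits around them at unit scale. We use two consequences.

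(a) Within unit distance of any point with $d\ge2$, the function $\log N$ increases by a definite amount. Otherwise $N$ would have a local maximum in some local limit, contrary to \eqref{E1}.

(b) Let $\varphi$ be $w/\sigma^2$ or $Y/\sigma^2$. Suppose that $\sup\varphi\le c+o(1)$ and $\varphi(o_j)\to c$, where $N(o_j)\asymp\sigma$; in the case of $Y$, suppose also that $c>0$. Then $\varphi\to c$ and $W\to0$ on $B_R(o_j)$ for every $R$. Indeed, $\varphi$ converges smoothly in the local limit. (For $Y$, note that $|df|\ge1$ at $o_j$, so the normalizing factor of $f$ does not tend to zero.) The limit solves \eqref{Sw}, so by the strong maximum principle it is constant and $W=0$. Now repeat this along chains of discs.

We claim that
\begin{equation}\label{neg}
\sup w\le o(\sigma^2),\qquad \sup Y\le o(\sigma^2).
\end{equation}
By \eqref{crude} and \eqref{exp}, $\varphi\le o(1)+C\min\{x,x^{-2}\}$. So a positive limit of $\sup\varphi$ would be approached at points with $N\asymp\sigma$. By (a) and (b) it would also be approached where $x$ is arbitrarily small, which is impossible.

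Insert \eqref{neg} into \eqref{exp} at a fixed $x$, let $j\to\infty$, and then let $x\to0$. This gives $\hat E_{11},\hat E_{22}\ge-o(\sigma^3)$ uniformly. Integrating \eqref{cons} from the nearer pole gives $\hat\lambda\ge-o(\sigma^3)$. These three functions have sum zero, so all of them are $o(\sigma^3)$.

Now take a limit of the collars with the metrics $\hat g$, based at arbitrary boundary points. The limit of $w/\sigma^2$ is nonpositive, and it is $\hat g$-subharmonic by \eqref{Sw}. By \eqref{exp} it is $O(x^{3/2})$. Hopf's lemma shows that it vanishes. By (a) and (b), it follows that $W\to0$ wherever $N\asymp\sigma$.

So $N^3|W|=o(\sigma^3)$ where $N\asymp\sigma$. The same holds where $N\gg\sigma$ by \eqref{exp}, and where $N\ll\sigma$ by \eqref{crude}. This contradicts the definition of $\sigma$.
\end{proof}

\section{The static limit and the proof of Theorem \ref{main}}\label{s6}

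\subsection{Convergence}
We use the focusing argument of Witten and Yau \cite{WY}, in its Riccati form. By \eqref{E1} and \eqref{E2}, the Riemannian metric $h+N^2dt_E^2+f^2d\chi^2$ has $\Ric\ge-3-2|\tau|^2$. By Lemma \ref{asym} and Proposition \ref{sigma}, the level sets of $N$ in this metric have mean curvature
\[
|u|^{-1}\big(2+|u|^2+O(N^{-3})\big)=3+\tfrac12N^{-2}+O(N^{-3}).
\]
Fix a large level $N_1$, so that this is uniformly greater than $3$. Inward normal geodesics then have a focal point within bounded distance, as long as they stay where $\tau\to0$.

In particular, $\{d\le1\}$ lies at bounded distance from $\{N=N_1\}$. By \eqref{grad}, $N$ is bounded below at some point with $d=1$. Proposition \ref{neck} now shows that $A_j$ is bounded below. Hence $\mathcal R$ is bounded and $\tau\to0$ everywhere.

The focusing argument now bounds the diameter of $\{N\le N_1\}$ in $S$, and then \eqref{grad} bounds $\kappa_j$ below. The collar does not collapse, so neither does $S$. Therefore a subsequence of $(S,h,N,f)$ converges smoothly on compact sets to a static solution with $\kappa>0$. By Lemma \ref{asym}, $N^3W$ converges uniformly up to $\Gamma_\infty$. The limit inherits \eqref{exp} and the integrated form of \eqref{cons}.

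\subsection{The Weyl tensor of the limit}

\begin{prop}\label{static}
The limit satisfies $\lambda>0$, $\hat\lambda>0$ and $|\Psi|=3\lambda$.
\end{prop}
\begin{proof}
The function $Y$ vanishes on the horizon and at infinity, so $Y\le0$ by \eqref{Sw}. Then $\hat E_{22}\ge0$ by \eqref{exp}, and $\hat\lambda\ge0$ by \eqref{cons}.

The function $F$ equals $\hat\lambda\sin^{3/2}\theta$ on $\Gamma_\infty$ and vanishes on the other sides. By \eqref{F} we have $\Delta F\le3|b|^2F$, so $\lambda\ge0$. If $\lambda$ vanished somewhere on $S$, then \eqref{Sl} would give $W\equiv0$. In that case $w$ would be constant, whereas it equals $\kappa^2$ on the horizon and $-1$ at infinity. So $\lambda>0$.

It follows that $p\cdot u=1+\lambda>0$, so $u$ has no interior zeros and \eqref{SJ} holds throughout. Its coefficient $|u|^{-2}(D-6\lambda u)$ is bounded near the horizon. By Remark \ref{lift}, the function $J$, unless constant, has no maximum or minimum in the interior or on the open side $\Gamma_H$. It equals $1$ on the axes, and $J-1=(f/N)^2Z\to0$ at infinity. Hence $J\equiv1$. By \eqref{dw} we get $\bar u\Psi=-3\lambda u$, so $|\Psi|=3\lambda$.

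With $e_1=u/|u|$, \eqref{B} now gives $e_1\log\lambda=-3p_1$. Thus
\[
(\log N^3\lambda)'=3-3\,p\cdot u/|u|^2=O(x^2),
\]
and $N^3\lambda$ has a positive limit along every gradient line. So $\hat\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails for some $L$, there is a sequence $g_j$ with $\kappa_j\le L$ and $\Omega_j\to0$, no member of which is Kerr--AdS. Pass to the convergent subsequence found above. By Proposition \ref{static} and the uniform convergence of $(1+N^3)W$, the functions $\lambda_j$ and $\hat\lambda_j$ have no zeros for large $j$, and the first three terms of \eqref{pinch} tend to zero uniformly. So does the last term: $\tau_j\to0$ uniformly, and $|\tau_j|^2/|\lambda_j|\le CN^{-3}$ near infinity. By Proposition \ref{gap}, $g_j$ is Kerr--AdS for large $j$, a contradiction.
\end{proof}

\end{document}
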